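# Invariance principles for random walks in polynomially mixing dynamic environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove annealed and quenched invariance principles, with non-degenerate covariance, for uniformly elliptic random walks in dynamic random environments that mix polynomially and non-uniformly. No perturbative, symmetry, FKG, reversibility or ballisticity assumption is made. For nearest-neighbour walks on $\mathbb Z$, a covariance inequality suffices. This solves the diffusivity problem of Baldasso, Hilário, Kious and Teixeira. In every dimension we treat quasi-local functions of strongly mixing Markov chains. These include spin systems with a spectral gap, such as the East model, and the contact process at every supercritical rate.

## 1. Introduction

### 1.1 The model

Fix integers $d,\rho\ge1$. An *environment* is a random family $\omega=(\omega_z)_{z\in\mathbb Z^d\times\mathbb Z}$ of probability vectors on $\{y\in\mathbb Z^d:|y|\le\rho\}$, whose law is invariant under the space-time shifts $\theta_z$. Under the quenched law $P^\omega$, we have $X_0=0$ and
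$$P^\omega(X_{t+1}=x+y\mid X_t=x)=\omega_{(x,t)}(y).$$
Write $Z_t=(X_t,t)$, and let $\mathbb P$ be the joint law of environment and walk.

We always assume *uniform ellipticity*: there are $\kappa>0$ and a set $\mathcal Y$, not contained in an affine hyperplane, such that $\omega_z(y)\ge\kappa$ for all $y\in\mathcal Y$.

Given $v\in\mathbb R^d$, put $S_t=X_t-tv$. Let $B_n\in C([0,1],\mathbb R^d)$ be the linear interpolation of $t/n\mapsto S_t/\sqrt n$.

The *annealed invariance principle* (AIP) holds if $X_n/n$ converges a.s. to a deterministic $v$, and $B_n$ converges in law under $\mathbb P$ to a Brownian motion with **positive definite** covariance. The *quenched invariance principle* (QIP) holds if the same convergence also takes place under $P^\omega$ for almost every $\omega$.

### 1.2 Previous results

The general theory concerns environments that mix uniformly over the past, or over the past observations of the walker [4, 8, 13, 18]. Quenched theorems of this kind are in [7, 15, 16]. Without uniformity, the best results I know are the following.

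- Blondel, Hilário and Teixeira [9] proved a law of large numbers for nearest-neighbour walks on $\mathbb Z$ under polynomial mixing, and left fluctuations as an open question. Allasia [1] extended their theorem to bounded jumps on $\mathbb Z$.
- Baldasso, Hilário, Kious and Teixeira [5] proved that $\inf_n\mathbb P(|X_n|\ge n^\xi)>0$ for a small $\xi>0$ in $d=1$. They assume polynomial decoupling, symmetry, FKG and weak interaction. They ask whether a large decoupling exponent implies diffusivity and a central limit theorem (CLT).
- Avena, Blondel and Faggionato [3] proved an annealed invariance principle for Markov environments with a spectral gap, in a perturbative regime.
- Allasia, Baldasso, Blondel and Teixeira [2] proved an annealed CLT for environments with an exact "random Markov property". They ask for a CLT on the East model for all parameters.
- For the contact process, Mountford and Vares [19] proved an annealed CLT in $d=1$ at every supercritical rate. See [6] for laws of large numbers in all dimensions.

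### 1.3 New results

For $d=1$, consider the following condition.

**(D)** If $|f|,|g|\le1$ are functions of $\omega$ in two subsets of $[-L,L]^2$ at distance at least $r\ge 1$, then $|\operatorname{Cov}(f,g)|\le C_0L^2r^{-\alpha}$.

Condition **(D$_{\rm time}$)** requires this only when the first set lies at least $r$ time units before the second.

**Theorem 1.** *There is an absolute constant $\alpha_0$ with the following property. Let $d=1$, let the jumps be $\pm1$, and let $\alpha\ge\alpha_0$. Then, for any $C_0$ and $\kappa$, condition (D$_{\rm time}$) implies the AIP and condition (D) implies the QIP.*

The decoupling hypothesis of [5] implies (D). Indeed, it couples the environment with a field for which the covariance in (D) vanishes, and the coupling fails with probability $O(L^2r^{-\alpha})$.

Theorem 1 therefore solves open problem (d) of [5]. It applies to every interaction strength $\delta<1/2$, without symmetry or FKG, which answers (a) and those two parts of (b). For symmetric walks $v=0$, which answers (c). It also excludes the anomalous diffusion asked about in (e) when the exponent is large.

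In general dimension, let $\eta=(\eta_t(x))_{(x,t)\in\mathbb Z^{d+1}}$ be a shift-invariant field with values in a standard Borel space, such that $(\eta_t)_{t\in\mathbb Z}$ is a Markov chain. Let $\omega_z=\omega_0(\theta_z\eta)$. The environment $\omega$ itself need not be Markov. Put
$$\mathcal G_I=\sigma(\eta_t:t\in I),\qquad \omega^k_{(x,t)}=\mathbb E[\omega_{(x,t)}\mid\mathcal G_{[t-k,t+k]}].$$
We use three conditions.

**(M)** $|\operatorname{Cov}(f,g)|\le C_0r^{-\alpha}$ whenever $|f|,|g|\le1$, $f$ is $\mathcal G_{\le0}$-measurable and $g$ is $\mathcal G_{\ge r}$-measurable.

**(L)** $\mathbb E|\omega_0-\omega^k_0|_1\le C_0k^{-\alpha}$ for all $k\ge1$.

**(S)** Let $|g|,|g'|\le1$ be functions of $\omega$ in $[-L,L]^{d+1}$ and in its translate by $(x,0)$ respectively, where $|x|\ge L^2$. If both are 1-Lipschitz in each $\omega_z$ for the $\ell^1$ norm, then $\mathbb E|\operatorname{Cov}(g,g'\mid\mathcal G_{\le0})|\le C_0L^{d+1-\alpha}$.

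Condition (M) is ordinary strong mixing, (L) is quasi-locality in time, and (S) is a weak form of finite speed of propagation.

**Theorem 2.** *Let $d\ge1$ and assume (M) and (L).*

1. *If $\alpha>4d+4$, the law of $(\eta_{t+s}(X_t+\cdot))_{s\ge0}$ converges in total variation as $t\to\infty$. The limit is absolutely continuous with respect to the law of $(\eta_s)_{s\ge0}$.*
2. *There is $\alpha_d$, depending only on $d$, such that the AIP holds if $\alpha\ge\alpha_d$. If (S) also holds, so does the QIP.*

**Corollary 3.** *In every dimension, the QIP holds for every uniformly elliptic walk with bounded jumps whose transition probabilities are a local function of one of the following:*

1. *a stationary, translation-invariant spin system with bounded finite-range rates and an $L^2$ spectral gap, for example the East or FA-1f model at any density;*
2. *the contact process in its upper invariant measure, for any $\lambda>\lambda_c$;*
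3. *the Gaussian sign fields or confetti fields of [5], defined on $\mathbb Z^{d+1}$, with a large enough decay exponent.*

Part 1 answers the question of [2] about the East model. Some spatial hypothesis is necessary for the QIP, as spatially constant environments show.

**Scope.** The thresholds $\alpha_0$ and $\alpha_d$ given by the proofs are very large, and I have not optimized them. The walks are in discrete time, so continuous-time environments are read at integer times. Condition (D$_{\rm time}$) is stronger than the hypothesis of [9]. I do not prove that a covariance inequality alone suffices for $d\ge2$, and conservative environments such as the exclusion process are not covered.

### 1.4 Ideas and conventions

At time $n$ the walker has only polynomially many possible positions. A union bound therefore decouples it from the environment $n^\varepsilon$ time units ahead. The difficulty is to cross this gap. The forced steps of Comets and Zeitouni [13] cross only gaps of length $O(\log n)$.

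In dimension one we cross the gap by monotonicity, a tool used for laws of large numbers in [9, 14]. The main work is then positivity of the variance. We show that zero diffusivity forces the variance to be $O(\log n)$, whereas ellipticity forces it to be at least of order $\log^2n$ along a subsequence.

In general dimension we descend through dyadic scales. This shows that the environment seen from the walker has a bounded density up to a small error, uniformly in time. A bounded number of forced steps then erases a fixed fraction of the memory. The combination is modelled on Lasota–Yorke inequalities and Harris' ergodic theorem.

Constants $c,C$, and the meaning of "large $n$", may depend on the model. An error is *negligible* if it is $O(n^{a-a'\alpha})$, where $a$ and $a'>0$ depend only on $d$. Finitely many such exponents occur. We take $\alpha$ so large that all negligible errors are $O(n^{-200})$.

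## 2. A criterion for the invariance principles

Let $X,X'$ be two walks that are independent given $\omega$, and let $\mathcal H_t=\sigma(X_s,X'_s:s\le t)$. Fix $\varepsilon=10^{-4}$ and $m_n=\lfloor n^{1/10}\rfloor$. Given $t$ and $m$, write
$$\Delta=X_{t+m}-X_t,\qquad \Delta'=X'_{t+m}-X'_t,\qquad\bar\varphi=\varphi-\mathbb E\varphi(X_m).$$
The following conditions are required for all large $n$, all $t\le n$ and all $A\in\mathcal H_t$.

**(F1)** For $m\le n$ and 1-Lipschitz $\varphi$,
$$|\mathbb E[1_A\bar\varphi(\Delta)]|\le n^\varepsilon\mathbb P(A)+n^{-100}.$$

**(F2)** For $m=m_n$, $A\subset\{|X_t-X'_t|\ge m^3\}$, and 1-Lipschitz $\varphi,\psi$ bounded by $b\in[1,n]$,
$$|\mathbb E[1_A\bar\varphi(\Delta)\bar\psi(\Delta')]|\le bn^\varepsilon\mathbb P(A)+n^{-100}.$$

**(F3)** For $m=m_n$ and each fixed unit vector $e$,
$$\mathbb E[1_A(e\cdot(\Delta-\Delta'))^2]\ge m^{3/4}\mathbb P(A)-n^{-100}.$$

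**Proposition 4.** *Assume (F1). Then there are $v$ and $\Sigma\ge0$ such that $X_n/n\to v$ a.s.,*
$$\mathbb E[S_nS_n^{\mathsf T}]=n\Sigma+O(n^{2/3}),\tag{2.1}$$
*and $B_n$ converges under $\mathbb P$ to Brownian motion with covariance $\Sigma$. If (F3) also holds, then $\Sigma>0$. If all three conditions hold, so does the QIP.*

*Proof.* We use twice the following standard consequence of the de Bruijn–Erdős lemma. If $|a_{s+t}-a_s-a_t|\le C(s+t)^\beta$ with $0<\beta<1$, then $a_n=an+O(n^\beta)$ for some $a$. The rate follows by comparing $a_{2n}/2n$ with $a_n/n$.

**Step 1: a martingale.** By (F1), the sequence $\mathbb EX_n$ is almost additive. Hence $\mathbb EX_n=nv+O(n^\varepsilon)$ for some $v$.

Apply (F1) to the events where the conditional mean of $\bar\varphi(\Delta)$ is above $2n^\varepsilon$ or below $-2n^\varepsilon$. This gives
$$\mathbb P\big(|\mathbb E[\bar\varphi(\Delta)\mid\mathcal H_t]|>2n^\varepsilon\big)\le2n^{-100}.\tag{2.2}$$
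For $t\le n$, let $M_t=\mathbb E[S_n\mid\mathcal H_t]$, and define $M'_t$ likewise. We always have $|M_t-S_t|\le Cn$. By (2.2), we have $|M_t-S_t|\le Cn^\varepsilon$ outside an event of probability $Cn^{-100}$. Thus $\|M_t-S_t\|_{100}\le Cn^\varepsilon$, and the increments of $M$ obey the same bound.

For $t+m\le n$, the Burkholder and Doob inequalities give
$$\|M_{t+m}-M_t\|_{100}+\Big\|\max_{s\le m}|S_{t+s}-S_t|\Big\|_{100}\le Cn^\varepsilon\sqrt m.\tag{2.3}$$
The strong law follows by Borel–Cantelli.

**Step 2: variances.** Fix a unit vector $e$. Put $V_m=\mathbb E(e\cdot S_m)^2$ and $\xi=e\cdot(S_{t+m}-S_t)$.

Suppose $m\ge m_n$ and $t+m\le n$. Truncate $\xi$ to $[-b,b]$ with $b=m^{3/5}$. By (2.3), this changes $\xi$ by $O(m^{-4})$ in $L^2$. The truncated square is a $2b$-Lipschitz function of $\Delta$, so (2.2) gives
$$\|\mathbb E[\xi^2\mid\mathcal H_t]-V_m\|_1\le Cbn^\varepsilon\le Cm^{2/3}.\tag{2.4}$$

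Now take $n=t+m$. Step 1 gives $\mathbb E[(e\cdot S_t)\xi]=O(n^{1/2+2\varepsilon})$. Hence $V_{t+m}=V_t+V_m+O(n^{2/3})$. For $m<m_n$ the same holds, using $|\xi|\le Cm$ in place of (2.4). Almost additivity and polarization prove (2.1).

Condition (F3) at $t=0$ gives $4V_{m_n}\ge m_n^{3/4}-1$. Together with (2.1), this forces $e\cdot\Sigma e>0$.

**Step 3: the two walks are rarely close.** From now on let $m=m_n$ and $N=\lfloor n/m\rfloor$. For $j<N$, let $\zeta_j\in\mathbb R^{2d}$ be the increment of $(M,M')$ over $[jm,(j+1)m]$. Put
$$\Gamma_j=\mathbb E[\zeta_j\zeta_j^{\mathsf T}\mid\mathcal H_{jm}],\qquad A_j=\{|X_{jm}-X'_{jm}|<m^3\}.$$
Replacing $(M,M')$ by $(S,S')$ changes $\Gamma_j$ by $O(n^{2\varepsilon}\sqrt m)$ in $L^1$. By Step 2, the two diagonal blocks of $\Gamma_j$ are therefore within $Cm^{2/3}$ of $m\Sigma$ in $L^1$.

Assume (F2) and (F3). The same truncation, with (F2) in place of (F1), bounds the off-diagonal blocks on $A_j^c$ by $Cm^{2/3}$ in $L^1$. On $A_j$ they are bounded by $\operatorname{tr}\Gamma_j$.

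Let $Y_j=e\cdot(M_{jm}-M'_{jm})$ and $h(y)=(m^6+y^2)^{1/2}$. The remainders
$$R_j=h(Y_{j+1})-h(Y_j)-h'(Y_j)(Y_{j+1}-Y_j)$$
are nonnegative. Since $Y$ is a martingale with $Y_0=0$,
$$\sum_{j<N}\mathbb ER_j\le\mathbb E|Y_N|\le Cn^{1/2+\varepsilon}.$$
On $A_j$, outside an event of probability $Cn^{-100}$, we have $|Y_j|,|Y_{j+1}|\le2m^3$ and
$$(Y_{j+1}-Y_j)^2\ge\tfrac12(e\cdot(\Delta-\Delta'))^2-Cn^{2\varepsilon}.$$
Also $h''\ge cm^{-3}$ on $[-2m^3,2m^3]$. So (F3) gives $\mathbb ER_j\ge cm^{-3}(\mathbb P(A_j)-Cn^{-99})$. It follows that $\sum_j\mathbb P(A_j)\le Cm^3n^{1/2+\varepsilon}$, and hence
$$\frac1n\sum_{j<N}\|\Gamma_j-m(\Sigma\oplus\Sigma)\|_1\le Cm^{-1/3}+Cm^4n^{\varepsilon-1/2}\le Cn^{-1/30}.\tag{2.5}$$

**Step 4: Lindeberg replacement.** Let $W,W'$ be independent Brownian motions with covariance $\Sigma$. We claim that, for every bounded Lipschitz function $F$ of two paths,
$$|\mathbb EF(B_n,B'_n)-\mathbb EF(W,W')|\le C_Fn^{-c}.\tag{2.6}$$

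Let $k=\lfloor n^{1/300}\rfloor$ and $x_i=n^{-1/2}\sum_{j<iN/k}\zeta_j$ for $0\le i\le k$. By (2.3), the polygon through the points $(i/k,x_i)$ is at expected uniform distance $O(n^\varepsilon k^{-1/3})$ from $(B_n,B'_n)$. The corresponding bound holds for Brownian motion.

Regard $F$ on such polygons as a function on $\mathbb R^{2dk}$, and convolve it with a Gaussian of covariance $k^{-2}I$. This changes it by $O(k^{-1/2})$, and makes its second and third derivatives $O(k^2)$ in operator norm.

Replace the $\zeta_j$ one at a time, starting from the last, by independent centred Gaussians of covariance $m(\Sigma\oplus\Sigma)$. Each $\zeta_j$ moves the argument by at most $\sqrt{k/n}\,|\zeta_j|$. In Taylor's formula, the first-order terms have mean zero. The second-order terms are controlled by (2.5). The third-order terms are controlled by
$$n^{-3/2}\sum_j\mathbb E|\zeta_j|^3\le Cn^{3\varepsilon}\sqrt{m/n}.$$
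The total replacement error is $O(k^4n^{-1/30})$, which proves (2.6). If $F$ depends only on the first path, only the first diagonal block is used. Thus (F1) alone gives annealed convergence.

**Step 5: quenched convergence.** We follow Bolthausen and Sznitman [10]. Let $F_0$ be bounded and Lipschitz, with $\mathbb EF_0(W)=0$. Applying (2.6) to $F_0\otimes F_0$ gives
$$\mathbb E\big[(E^\omega F_0(B_n))^2\big]\le Cn^{-c}.$$
Take $n_i=i^q$ with an integer $q>1/c$. Borel–Cantelli, applied to a countable convergence-determining family, gives quenched convergence along $(n_i)$ for almost every $\omega$.

For $n_i\le n\le n_{i+1}$ we have $B_n(t)=\sqrt{n_{i+1}/n}\,B_{n_{i+1}}(tn/n_{i+1})$. Since $n_{i+1}/n_i\to1$, convergence holds along the full sequence. ∎

We will verify (F3) through the quenched variance $q_m=\operatorname{Var}^\omega(e\cdot X_m)$. Conditional independence of the two walks gives
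$$\mathbb E[1_A(e\cdot(\Delta-\Delta'))^2]\ge\mathbb E[1_A\,q_m\circ\theta_{Z_t}].\tag{2.7}$$
Let $u(x,s)$ be the quenched mean of $e\cdot X_m$ for a walk started from $x$ at time $s$. Then $u(Z_s)$ is a $P^\omega$-martingale. Orthogonality of its increments gives, for $1\le\ell\le m$,
$$q_m\ge\frac1\ell\sum_{s=0}^{m-\ell}E^\omega\operatorname{Var}^\omega\big(u(Z_{s+\ell})\mid Z_s\big).\tag{2.8}$$
We also use an elementary bound. If $a\ge b$, $P(Y\ge a)\ge p$ and $P(Y\le b)\ge p$, then
$$\operatorname{Var}Y\ge p(a-b)^2/2.\tag{2.9}$$

## 3. Proof of Theorem 1

Given $\omega$, sample independent arrows $a_z,a'_z\in\{\pm1\}$ with law $\omega_z$. The walks $X$ and $X'$ follow $a$ and $a'$. By conditional independence, the field $(\omega,a,a')$ satisfies the same covariance bounds as $\omega$.

Let $D_m(z)$ be the displacement after following the arrows $a$ for $m$ steps from $z$. Paths of the same parity cannot cross. Hence
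$$x\mapsto x+D_m(x,t)\quad\text{is nondecreasing on each parity class.}$$

We use (D$_{\rm time}$) in the following form. Suppose that $f$ and a random site $Y\in[-L,L]$ are determined by the field at times $<t$, and that each $g_x$ is determined by the field at times $\ge t+r$, all within $[-L,L]^2$. If $|f|,|g_x|\le1$ and $\mathbb Eg_x=\mu$ for all $x$, then summing over the values of $Y$ gives
$$|\mathbb E[fg_Y]-\mu\,\mathbb Ef|\le CL^3r^{-\alpha}.\tag{3.1}$$

### 3.1 Conditions (F1) and (F2)

Let $r=\lfloor n^{\varepsilon/2}\rfloor$. Condition (F1) is trivial for $m\le r$. For $m>r$, set
$$\Delta^\pm=\pm r+D_{m-r}(X_t\pm r,\,t+r).$$
Monotonicity gives $\Delta^-\le\Delta\le\Delta^+$. By (3.1), up to negligible errors,
$$\mathbb E[1_A(\Delta^+-\Delta^-)]=2r\,\mathbb P(A),\qquad \mathbb E[1_A\bar\varphi(\Delta^-)]=\mu_\varphi\,\mathbb P(A).$$
Here $\mu_\varphi=\mathbb E\bar\varphi(X_{m-r}-r)$ satisfies $|\mu_\varphi|\le2r$. This proves (F1).

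For (F2), assume (D). Replacing both increments by their lower bounds costs $8br\,\mathbb P(A)$ plus a negligible error. Sum over the values of $(X_t,X'_t)$. Decouple the past from the two restarted paths, and then decouple these paths, which use arrows at distance at least $m$ from each other. The result is $\mu_\varphi\mu_\psi\mathbb P(A)$, up to a negligible error. Since $|\mu_\varphi\mu_\psi|\le4br$, this proves (F2).

Proposition 4 now provides $v$ and $\sigma^2=\Sigma\ge0$. Ellipticity gives $|v|\le1-2\kappa$.

### 3.2 The walker samples its future fairly

The error in (3.1) grows with the age of the walker. The next lemma removes this dependence after averaging in time. It uses a renormalization of the type in [9].

**Lemma 5.** *Fix $\gamma\in(0,1)$ and an integer $J\ge10$. Assume (D$_{\rm time}$) with $\alpha$ large in terms of $\gamma$ and $J$. The following holds for all large $L$.*

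*Let $|f|,|g|\le1$ be functions of the field in $[-L,L]\times[0,L]$, with $\mathbb Eg=0$. Suppose that, for some $s\ge0$, $f$ depends only on times $<s$ and $g$ only on times $\ge s+L^\gamma$. Then, for all $n\ge L^{6J}$,*
$$\mathbb P\Big(\Big|\frac1n\sum_{t<n}(fg)\circ\theta_{Z_t}\Big|>L^{-J}\Big)\le n^{-J}.$$

*Proof.* Let $Y_n(z)$ be the same average along the arrow path from $z$. Set
$$p=4J+12,\quad n_0=L^{3J},\quad n_{i+1}=n_i^2,\quad\lambda_0=\tfrac12L^{-J},\quad\lambda_{i+1}=\lambda_i+9/n_i.$$
We prove by induction that $p_i:=\mathbb P(|Y_{n_i}(0)|>\lambda_i)\le n_i^{-p}$.

For $i=0$, put $\xi_t=(fg)\circ\theta_{Z_t}$ for $t<n_0$. Let $\mathcal F_t$ be generated by the field in $[-2n_0,2n_0]\times[0,t)$. By (3.1),
$$\|\mathbb E[\xi_t\mid\mathcal F_t]\|_1\le Cn_0^3L^{-\gamma\alpha}.$$
Along each residue class modulo $L+1$, the variables $\xi_t-\mathbb E[\xi_t\mid\mathcal F_t]$ are bounded martingale differences. The Azuma and Markov inequalities give
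$$p_0\le CL\exp(-cL^{J-1})+CL^Jn_0^3L^{-\gamma\alpha}\le n_0^{-p}.$$

For the induction step, call an index $0\le j<n_i$ *bad* if $|Y_{n_i}(x,jn_i)|>\lambda_i$ for some $|x|\le n_i^2$. Each index is bad with probability at most $3n_i^2p_i$. If at most nine indices are bad, then $|Y_{n_{i+1}}(0)|\le\lambda_{i+1}$.

Otherwise there are four bad indices with mutual differences at least three. The corresponding events are separated in time by at least $n_i$. Therefore
$$p_{i+1}\le n_i^4\big((3n_i^2p_i)^4+Cn_i^{4-\alpha}\big)\le n_i^{-2p},$$
provided $\alpha\ge2p+9$ and $L$ is large.

Finally, given $n\ge n_0^2$, choose $i$ with $n_i^2\le n<n_i^4$. Cut the path into pieces of length $n_i$, and take a union bound over their possible starting points. Outside an event of probability $3n^2n_i^{-p}\le n^{-J}$, we get $|Y_n(0)|\le\lambda_i+1/n_i\le L^{-J}$. ∎

### 3.3 The variance is positive

Assume only (D$_{\rm time}$), and suppose that $\sigma=0$. Then $V_n=\mathbb ES_n^2=O(n^{2/3})$ by (2.1). We first improve this to
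$$V_n=O(\log n).\tag{3.2}$$

Let $Q$ be a weak limit point of $n^{-1}\sum_{t<n}\mathbb P(\theta_{Z_t}a\in\cdot)$ on the compact space $\{\pm1\}^{\mathbb Z^2}$. The map $a\mapsto\theta_{Z_1}a$ is continuous, so the walk has stationary increments under $Q$. Put $V^Q_n=E_QS_n^2$.

Apply Lemma 5 with $\gamma=10^{-7}$ and $J=10$. For functions $f,g$ of the arrows as in that lemma,
$$|E_Q[fg]|\le L^{-10}.\tag{3.3}$$

For large $n$, set
$$L=10n,\qquad r=r_n=\lceil L^\gamma\rceil,\qquad m=n-r,\qquad s\in\{0,n\}.$$
We compare two random variables. The first is $U=S_{s+n}$ under $Q$. The second, $\widetilde U$, is the sum of $S_s$ under $Q$ and an independent copy of $S_m$ under $\mathbb P$. Both are bounded by $4n$.

Fix $\lambda\in[200,4n]$. Choose integers $y^\pm\equiv r\pmod 2$ with $\pm(y^\pm-vr)\in[\lambda/100,\lambda/100+2]$, and put
$$U^\pm=S_s+D_m(X_s+y^\pm,\,s+r)-vm.$$
Apply (3.3) to
$$f=1\{X_s=x\},\qquad g=1\{D_m(x+y^\pm,s+r)=x'\}-\mathbb P(X_m=x'),$$
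and sum over $x,x'$. This shows that the law of each $U^\pm$ is within $Cn^{-8}$ of that of $\widetilde U$ in total variation.

On the event $|S_{s+r}-S_s|\le\lambda/100$, monotonicity gives
$$U^--\lambda/50\le U\le U^++\lambda/50.$$
Treating the two tails separately, we obtain
$$\Pr(|U|>\lambda)\le\Pr(|\widetilde U|>0.98\lambda)+2Q(|S_r|>\lambda/100)+Cn^{-8},$$
and the same inequality with $U$ and $\widetilde U$ exchanged. Integrate against $2\lambda\,d\lambda$. With $\mathcal E_n=10^5(1+V^Q_{r_n})$, this gives
$$EU^2\le1.05\,E\widetilde U^2+\mathcal E_n,\qquad E\widetilde U^2\le1.05\,EU^2+\mathcal E_n.\tag{3.4}$$

Taking $s=0$ gives $V^Q_n\le1.05V_m+\mathcal E_n$, so $V^Q_n=O(n^{2/3})$. By stationarity $E_QS_n$ is linear in $n$, so it must vanish.

Taking $s=n$ now gives $V^Q_n+V_m\le1.05V^Q_{2n}+\mathcal E_n$. Eliminating $V_m$ between these two inequalities yields
$$V^Q_n\le0.6\,V^Q_{2n}+\mathcal E_n.$$
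Since $0.6\cdot2^{2/3}<1$, iteration gives $V^Q_n\le\sum_{j\ge0}0.6^j\mathcal E_{2^jn}$.

When $2^j\le n$ and $n$ is large, we have $r_{2^jn}\le n^{10^{-6}}$. The terms with $2^j>n$ sum to $O(1)$, because $V^Q_r\le4r^2$. Thus $\overline V(x)=\max_{k\le x}V^Q_k$ satisfies
$$\overline V(x)\le\tfrac14\,10^6\;\overline V\big(x^{10^{-6}}\big)+C.$$
Dividing by $\log x$ and iterating shows that $\overline V(x)=O(\log x)$. Every large $m$ has the form $n-r_n$, so (3.4) with $s=0$ proves (3.2).

We now contradict (3.2). Consider the gap
$$\Xi_t=2k+D_t(2k,0)-D_t(0,0)$$
between two arrow paths. It is nonnegative, is absorbed at $0$, and has mean $2k$ by stationarity. Hence $\mathbb P(\Xi_t>40k)\le1/20$.

If $0<\Xi_t\le40k$, the paths meet within $20k$ steps with conditional probability at least $\kappa^{40k}$. Since they merge only once,
$$\sum_{i\ge0}\mathbb P(0<\Xi_{20ki}\le40k)\le\kappa^{-40k}.$$
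So there is $t\le e^{Ck}$ with $\mathbb P(\Xi_t=0)\ge0.9$. For this $t$,
$$3.6k^2\le\mathbb E(\Xi_t-2k)^2\le4V_t\le Ck,$$
which is false for large $k$. Therefore $\sigma>0$, and the AIP is proved.

### 3.4 Condition (F3)

Assume (D). We construct environments that split the quenched law, and show that the walker visits them often.

Fix a large $j_0$. For $j\ge j_0$, set
$$t_{j_0}=4^{j_0},\qquad \ell_j=\lceil4^j/\sigma^2\rceil,\qquad t_{j+1}=t_j+\ell_j+2^j.$$
Choose $z_j^\pm=(x_j^\pm,t_j)$ with $x_j^\pm\equiv t_j\pmod2$ and $|x_j^\pm-vt_j\mp2^j|\le1$.

Let $E_j^\pm$ be the event that the arrow path from $z_j^\pm$ stays in $\{\pm(x-vt)\ge2^{j-1}\}$ for $\ell_j$ steps and ends in $\{\pm(x-vt)\ge5\cdot2^j\}$. By the AIP, $\mathbb P(E_j^\pm)$ converges to a positive absolute constant. The two events depend on arrows at distance at least $2^{j-1}$. By (D), there is an absolute $p\in(0,1/2)$ such that, if $j_0$ is large, the functions
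$$\pi_j(\omega)=P^\omega(E_j^+\cap E_j^-)$$
satisfy $\mathbb E\pi_j\ge2p$ for all $j\ge j_0$. Put $\Phi_j=\prod_{j_0\le i<j}\pi_i$.

If $X_{t_i}\ge x_i^+$ and $E_i^+$ occurs, then $S_{t_{i+1}}\ge3\cdot2^i$, and hence $X_{t_{i+1}}\ge x_{i+1}^+$. The same argument applies on the left. Since $|v|<1$, the walk can reach each of $z_{j_0}^\pm$, and it does so with quenched probability at least $\kappa^{t_{j_0}}$. Arrows are independent given $\omega$, so
$$\min\big\{P^\omega(X_{t_j}\ge x_j^+),\ P^\omega(X_{t_j}\le x_j^-)\big\}\ge c\,\Phi_j.\tag{3.5}$$

Choose an absolute integer $J\ge2000$ with $5^{-J}\le p^2$. If $j_0$ is large, Lemma 5 applies for every $j\ge j_0$ with
$$\gamma=1/3,\qquad L=5^j,\qquad f=\Phi_j,\qquad g=\pi_j-\mathbb E\pi_j.$$
Let $m=m_n$, $m'=\lceil m/2\rceil$ and $k=\lfloor\beta\log m\rfloor$. Here $\beta>0$ is an absolute constant so small that $5^{6Jk}\le m/2$ and $(p/5)^k\ge m^{-1/5}$ for large $m$. Put
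$$\overline\Phi_j=\frac1{m'}\sum_{s<m'}\Phi_j\circ\theta_{Z_{t+s}}.$$
Take a union bound over $j$ and over the values of $X_t$. By Lemma 5, outside an event of probability $n^{-150}$,
$$\overline\Phi_{j+1}\ge2p\,\overline\Phi_j-p^{2j}\qquad(j_0\le j<k).$$
Since $\overline\Phi_{j_0}=1$, induction then gives $\overline\Phi_k\ge p^k$.

For $s<m'$, let $G_s$ be the difference between the quenched mean positions at time $m-s$ of walks started from $z_k^+$ and $z_k^-$. Stationarity gives $\mathbb EG_s=x_k^+-x_k^-\ge1$, so $\mathbb EG_s^2\ge1$.

Use (2.8) with $\ell=t_k\le5^k$. The function $u$ is monotone on each parity class, so (2.9) and (3.5) give
$$\mathbb E[1_A\,q_m\circ\theta_{Z_t}]\ge c\,5^{-k}\sum_{s<m'}\mathbb E\big[1_A\,(\Phi_kG_s^2)\circ\theta_{Z_{t+s}}\big].$$
The function $\Phi_k$ depends on times $<t_k-2^{k-1}$, while $G_s$ depends on times $\ge t_k$. By (3.1), we may replace $G_s^2$ by its mean at a negligible cost. The right side is therefore at least
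$$c\,m(p/5)^k\,\mathbb P(A)-n^{-100}\ge m^{3/4}\,\mathbb P(A)-n^{-100}.$$
By (2.7), this is (F3). Proposition 4 completes the proof of Theorem 1. ∎

## 4. Proof of Theorem 2

### 4.1 Transfer operators

All functions in this section are bounded functions of $\eta$. A *density* is a nonnegative function of mean one. Define
$$U_yh=h\circ\theta_{-(y,1)},\qquad Th=\sum_yU_y\big(\omega_0(y)h\big),\qquad \Pi_kh=\mathbb E[h\mid\mathcal G_{\ge-k}].$$
If $\eta$ has density $f$, then $\theta_{Z_t}\eta$ has density $T^tf$.

Define $T_k$ like $T$, using $\omega^k$ instead of $\omega$. If $h$ is $\mathcal G_{\le j}$-measurable, then $T_kh$ is $\mathcal G_{\le\max(j,k)-1}$-measurable.

Let $\Lambda_t=(2\rho t+1)^d$, which bounds the number of possible positions at time $t$. Bounding transition probabilities by one gives
$$|T^th|,\ |T_k^th|\le\sum_{|y|\le\rho t}|h|\circ\theta_{-(y,t)}.\tag{4.1}$$
Coupling the walks in $\omega$ and $\omega^k$ step by step, and using (L), gives
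$$\|T^th-T_k^th\|_1\le Ct^{d+1}k^{-\alpha}\|h\|_\infty.\tag{4.2}$$

A *forced walk* takes prescribed steps, of length at most $\rho$, at a deterministic set of times, and otherwise follows $\omega$. Define the seminorm
$$\|h\|_*=\sup\big|\mathbb E\big[h\,E^\omega\Psi((\eta_t)_{t\ge0},X)\big]\big|,$$
where the supremum is over forced walks $X$ and measurable $|\Psi|\le1$. Directly from the definition,
$$\|Th\|_*,\ \|U_yh\|_*\le\|h\|_*\le\|h\|_1,\qquad\|\Pi_kT^kh\|_1\le\|h\|_*\quad(k\ge0).\tag{4.3}$$
For $k\ge1$ we also have
$$\|h\|_*\le\|\Pi_kh\|_1+Ck^{d+1-\alpha}\|h\|_\infty.\tag{4.4}$$
To see this, let the forced walk use $\omega^{k+j}$ at time $j$. Its quenched expectation becomes $\mathcal G_{\ge-k}$-measurable, and changes in $L^1$ by at most $C_0\sum_j\Lambda_j(k+j)^{-\alpha}$.

In Sections 4.2 and 4.3 we assume only $\alpha>4d+4$, and constants depend only on $d,\rho,\kappa,C_0,\alpha$.

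### 4.2 Densities regularize

Let $\mathcal C_k$ be the set of $\mathcal G_{\le k}$-measurable densities bounded by $\Lambda_{16k}+1$.

**Lemma 6.** *Let $f$ be a $\mathcal G_{\le2k}$-measurable density, and let $4k\le t\le16k$. There is $f'\in\mathcal C_k$ with*
$$\|T^tf-f'\|_*\le Ck^{2d+1-\alpha}\|f\|_\infty.$$

*Proof.* The density $g=T_k^tf$ is $\mathcal G_{\le k}$-measurable. By the Markov property, $\Pi_kg$ is $\mathcal G_{[-k,k]}$-measurable.

Each translate of $f$ in (4.1) has mean one and is $\mathcal G_{\le-2k}$-measurable. By (M), its image under $\Pi_k$ is within $C_0k^{-\alpha}\|f\|_\infty$ of $1$ in $L^1$. Hence
$$\delta:=\mathbb E(\Pi_kg-\Lambda_t)_+\le Ck^{d-\alpha}\|f\|_\infty.$$
Put $f'=\min(\Pi_kg,\Lambda_t)+\delta$. Since $\delta\le1$, we have $f'\in\mathcal C_k$. Moreover,
$$\|\Pi_k(g-f')\|_1\le2\delta,\qquad \|g-f'\|_\infty\le Ck^d\|f\|_\infty.$$
Now apply (4.4) and (4.2). ∎

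The bound on $f'$ does not depend on $\|f\|_\infty$. This allows iteration down to a bounded scale.

**Lemma 7.** *Let $f$ be a $\mathcal G_{\le t/8}$-measurable density, and let $k\le t/8$ be a power of two. There is $f_k\in\mathcal C_k$ with*
$$\|T^tf-f_k\|_*\le Ct^{2d+1-\alpha}\|f\|_\infty+Ck^{3d+1-\alpha}.$$

*Proof.* Let $K$ be the largest power of two with $8K\le t$. First apply Lemma 6 at scale $K$, for time $t-4(K-k)\in[4K,16K]$. Then apply it at the scales $j=K/2,K/4,\dots,k$, for time $4j$ at scale $j$. The times add up to $t$.

At scale $j<K$ the input belongs to $\mathcal C_{2j}$, so the error is at most $Cj^{3d+1-\alpha}$. By (4.3), the errors add. ∎

### 4.3 Loss of memory

**Proposition 8.** *If $h$ is $\mathcal G_{\le k}$-measurable and $\mathbb Eh=0$, then for all $t\ge k^2$,*
$$\|T^th\|_*\le Ck^{4d+2-\alpha}\|h\|_\infty.$$

*Proof.* We may assume that $k$ is large. Fix $y\in\mathcal Y$. If $g\in\mathcal C_j$, then $U_y^{3j}g$ is $\mathcal G_{\le-2j}$-measurable. By (M) and (4.4),
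$$\|U_y^{3j}g-1\|_*\le Cj^{2d+1-\alpha}.$$
By Lemma 7, we can therefore fix a power of two $j$ such that, for all large $k$,
$$\|U_y^{3j}T^{8k}f-1\|_*\le\tfrac12$$
for every $\mathcal G_{\le k}$-measurable density $f\le k^{\alpha-2d-2}$.

By ellipticity, $T^{3j}-\kappa^{3j}U_y^{3j}$ is a positive operator, and its $L^1$ norm is $1-\kappa^{3j}$. So any two such densities $f,f'$ satisfy
$$\|T^{9k}(f-f')\|_*\le2(1-\kappa^{3j})+\kappa^{3j}=2(1-c).$$
Apply this to the normalized positive and negative parts of $h$. If either exceeds the allowed bound, then $\|h\|_1\le2k^{2d+2-\alpha}\|h\|_\infty$. In both cases, (4.3) gives
$$\|\Pi_kT^{10k}h\|_1\le(1-c)\|h\|_1+2k^{2d+2-\alpha}\|h\|_\infty.\tag{4.5}$$

The environment $\omega^k$ has the same ellipticity constant as $\omega$. By conditional Jensen, it satisfies (L) with the same constant. Hence (4.5) also holds for $T_k$.

Since $\omega_0^k$ is $\mathcal G_{\ge-k}$-measurable, we have $\Pi_{k+1}T_k=T_k\Pi_k$. It follows that $\Pi_kT_k^s=\Pi_kT_k^s\Pi_k$. Each $h_s=\Pi_kT_k^sh$ has mean zero, is $\mathcal G_{\le k}$-measurable, and is bounded by $\Lambda_s\|h\|_\infty$. Applying (4.5) to $h_s$ gives, for $s\le k^2$,
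$$\|h_{s+10k}\|_1\le(1-c)\|h_s\|_1+Ck^{4d+2-\alpha}\|h\|_\infty.$$
The norms $\|h_s\|_1$ are nonincreasing. Iterating $\lfloor k/10\rfloor$ times gives $\|h_{k^2}\|_1\le Ck^{4d+2-\alpha}\|h\|_\infty$.

Finally, (4.2) and (4.4) bound $\|T^{k^2}h\|_*$ by
$$\|h_{k^2}\|_1+C\big(k^{2d+2-\alpha}+k^{3d+1-\alpha}\big)\|h\|_\infty.$$
Larger $t$ are covered by (4.3). ∎

*Proof of Theorem 2(1).* Apply Proposition 8 to $h=T_k1-1$ with $k=\lfloor\sqrt t\rfloor$. Together with (4.2), this gives
$$\|T^{t+1}1-T^t1\|_*\le Ct^{(4d+2-\alpha)/2}.$$
This is summable. By (4.3), the densities $\Pi_0T^t1$ converge in $L^1$, which is the assertion. ∎

### 4.4 Conditions (F1) and (F2)

Let $k=\lfloor n^{\varepsilon/3}\rfloor$ and $\mathcal G=\mathcal G_{\le t+k}$. For $A\in\mathcal H_t$, put
$$w_{x,x'}=P^{\omega^k}(A,\ X_t=x,\ X'_t=x').$$
These weights are $\mathcal G$-measurable. As in (4.2), their total $L^1$ distance from the corresponding weights in $\omega$ is negligible.

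Let $g_x$ be the quenched mean of $\bar\varphi(\Delta)$ for a walk started at $(x,t)$. Deleting the first $\min(k^2,m)$ increments from $\Delta$ changes $\bar\varphi(\Delta)$ by at most $\rho k^2$. Let $g_x^\circ$ be the quenched mean after this deletion, so that $|\mathbb Eg_x^\circ|\le\rho k^2$. Proposition 8 and duality give
$$\|\mathbb E[g_x^\circ\mid\mathcal G]-\mathbb Eg_x^\circ\|_1\le Cnk^{4d+2-\alpha}.$$
Therefore
$$|\mathbb E[g_x\mid\mathcal G]|\le2\rho k^2+R_x,\qquad\text{with }\|R_x\|_1\text{ negligible}.\tag{4.6}$$
Multiplying by $w_{x,x'}$, taking expectations and summing proves (F1).

For (F2), assume (S), and define $g'_{x'}$ in the same way using $\bar\psi$. The functions $g_x/2b$ and $g'_{x'}/2b$ are bounded by one and are 1-Lipschitz in each $\omega_z$. They depend on the boxes of radius $L=\rho m$ centred at $(x,t+k)$ and $(x',t+k)$.

Since $|x-x'|\ge m^3\ge L^2$, condition (S) shows that $\operatorname{Cov}(g_x,g'_{x'}\mid\mathcal G)$ is negligible in $L^1$. By (4.6), the product of the conditional means is at most $2b(2\rho k^2+R_x)$ in absolute value. Summing against the weights proves (F2).

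### 4.5 Condition (F3)

This step does not use (S). Let $m=m_n$. We may assume $\mathbb P(A)\ge n^{-101}$, since otherwise (F3) is trivial. Normalize the function
$$\sum_{x,x'}w_{x,x'}\circ\theta_{-(x,t)}$$
to a density $f$. Then $f$ is $\mathcal G_{\le m/16}$-measurable and $f\le Cn^{d+101}$. Up to a negligible error,
$$\mathbb E[1_A\,q_m\circ\theta_{Z_t}]=\mathbb P(A)\,\mathbb E[fq_m].$$
By (2.7), it suffices to show that $\mathbb E[fq_m]\ge cm$.

Choose $y,y'\in\mathcal Y$ with $e\cdot(y-y')>0$. For an integer $\ell$ and $m/2\le s\le m-\ell$, put
$$G_s=u\big(Z_s+\ell(y,1)\big)-u\big(Z_s+\ell(y',1)\big).$$
By ellipticity, (2.8) and (2.9),
$$q_m\ge\frac{\kappa^\ell}{2\ell}\sum_{m/2\le s\le m-\ell}E^\omega G_s^2.\tag{4.7}$$

Let $\mathfrak b=\sum_x(e\cdot x)\,\omega_0(x)$ be the local drift. Note that $|\mathbb E[\mathfrak bh]|\le\rho\|h\|_*$ for every $h$. Expanding $u$ as the initial position plus a sum of mean drifts gives
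$$\mathbb E[fE^\omega G_s]=\ell\,e\cdot(y-y')+\sum_{0\le i<m-s-\ell}\mathbb E\big[\mathfrak b\;T^i(U_y^\ell-U_{y'}^\ell)T^sf\big].\tag{4.8}$$

We bound the last sum independently of $\ell$. The term $i=0$ is at most $2\rho$. For $1\le i\le m$, let $j$ be the largest power of two with $j^2\le i$. Lemma 7 gives $f_j\in\mathcal C_j$ with $\|T^sf-f_j\|_*\le Cj^{3d+1-\alpha}$, up to a negligible error.

The function $U_y^\ell f_j-1$ has mean zero, is $\mathcal G_{\le j}$-measurable, and is bounded by $Cj^d$. By Proposition 8 and (4.3), again up to a negligible error,
$$\|T^i(U_y^\ell T^sf-1)\|_*\le Cj^{5d+2-\alpha}\le Ci^{-2}.$$
The same holds for $y'$. Hence the sum in (4.8) is bounded by a constant independent of $\ell,s,m$ and $f$.

Fix $\ell$ so large that the right side of (4.8) is at least $1$. Jensen's inequality gives $\mathbb E[fE^\omega G_s^2]\ge1$, and (4.7) gives $\mathbb E[fq_m]\ge cm$. This proves (F3). Theorem 2(2) now follows from Proposition 4. ∎

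## 5. Proof of Corollary 3

**Spin systems.** Take $\eta$ to be the system at integer times. Condition (L) is trivial, and the spectral gap gives (M) with exponential decay. For the East and FA-1f models, the gap is positive at every density in $(0,1)$ [12].

For (S), use the graphical construction. Outside an event of probability $Ce^{-cL}$, the environment in each box agrees with the one obtained from $\mathcal G_{\le0}$ using only the Poisson marks at positive times within spatial distance $L^2/3$ of the centre of that box. The two sets of marks are independent given $\mathcal G_{\le0}$. This proves (S).

**Factors of i.i.d. fields.** Suppose that $\eta$ is i.i.d. on $\mathbb Z^{d+1}$, and that
$$\mathbb E\big|\omega_0-\mathbb E[\omega_0\mid\eta|_{[-r,r]^{d+1}}]\big|_1\le Cr^{-\alpha}.\tag{5.1}$$
Then (M) is trivial and (L) follows from (5.1). For (S), replace each $\omega_z$ in the two boxes by its approximation with $r=L$. This costs $CL^{d+1-\alpha}$ in $L^1$, and for large $L$ it makes $g$ and $g'$ conditionally independent.

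To check (5.1), it suffices to find any function of $\eta|_{[-r,r]^{d+1}}$ within $Cr^{-\alpha}$ of $\omega_0$ in $L^1$.

- *Contact process.* Let $\eta$ record the graphical construction. A site is infected exactly when its dual process survives forever. For $\lambda>\lambda_c$, the dual survives to time $s$ and later dies with probability at most $Ce^{-cs}$ ([11] and [17, Part I, Theorem 2.30]). Approximate infection by survival of the dual for time $\sqrt r$ inside the box of radius $r$. By finite speed of propagation, (5.1) holds for every $\alpha$.
- *Gaussian fields.* Consider the sign of $q*\eta$, where $\eta$ is standard Gaussian, $q\not\equiv0$ and $|q(z)|\le C(1+|z|)^{-\beta}$. Truncating $q$ at radius $r$ removes an independent Gaussian with standard deviation $O(r^{(d+1)/2-\beta})$. The remaining Gaussian has bounded density for large $r$, so the sign changes with probability $O(r^{(d+1)/2-\beta})$. Positivity of $q$ is not needed.
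- *Confetti.* Let $\eta$ record the marked Poisson points in each unit cube. If the radii have tail $O(r^{-\beta})$ with $\beta>d+1$, then a ball centred outside $[-r,r]^{d+1}$ covers the origin with probability $O(r^{d+1-\beta})$.

In the last two cases, (5.1) holds with $\alpha\ge\alpha_d$ once $\beta$ is large. Theorem 2 then applies in every case. ∎
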